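# Boundedly many perfect matchings cover every bridgeless cubic graph

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that there is an absolute constant $k$ such that the edges of every bridgeless cubic graph can be covered by $k$ perfect matchings. This settles the weak forms of the conjectures of Berge and of Fan and Raspaud. The best previous bound for such a cover was logarithmic in the size of the graph. More generally, every $r$-graph can be covered by a number of perfect matchings that depends only on $r$.

## 1. Introduction

For a bridgeless cubic graph $G$, let $\mu_k(G)$ be the least number of edges left uncovered by $k$ perfect matchings. Jin and Steffen [8] study $\mu_3$ and the associated cores. Two conjectures lie behind this line of work.

- **Berge's conjecture** says that $\mu_5(G)=0$. It is equivalent [13] to the Berge–Fulkerson conjecture [7].
- **The Fan–Raspaud conjecture** [5] says that $G$ has three perfect matchings with empty intersection, or equivalently a cyclic core.

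Both have remained open even when $5$ and $3$ are replaced by arbitrary constants. These weak forms are stated as conjectures in, for example, [6].

Kaiser, Král' and Norine [9] showed that three perfect matchings can always cover $27/35$ of the edges. Extending their method, Mazzuoccolo [14] obtained the best general covering bound: $t$ perfect matchings suffice if $|E(G)|<2^t/\sqrt t$. Constant bounds were known only for special classes. For example, Berge's conjecture holds for claw-free graphs [17]. The Fan–Raspaud conjecture holds for claw-free graphs [16] and for graphs of oddness at most two [12].

An *$r$-graph* is an $r$-regular graph in which at least $r$ edges leave every vertex set of odd size. The $3$-graphs are exactly the bridgeless cubic graphs. Seymour's generalization [15] of the Berge–Fulkerson conjecture would imply that $2r-1$ perfect matchings cover any $r$-graph. Lai, Li and Yan [10] recently obtained bounds for dense $r$-graphs, and they note that the boundedness problem is unresolved even for $r=3$. We resolve it for every $r$.

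**Theorem 1.** For every $r\ge3$ there is an integer $k(r)$ such that the edges of every $r$-graph can be covered by $k(r)$ perfect matchings.

An edge lying in all members of a cover would leave its neighbouring edges uncovered. Hence:

**Corollary 2.** There is an absolute constant $k$ such that every bridgeless cubic graph $G$ satisfies $\mu_k(G)=0$ and has $k$ perfect matchings with empty intersection.

Our constant is enormous. The conjectured values $5$ and $3$ remain open.

**Outline.** We decompose the graph along cuts of bounded size into highly connected pieces. Edges spread over a subtree of bounded branching are covered by gluing matchings along cuts (Sections 3 and 4). Prescribing a matching on a cut has little effect deep inside that cut (Section 5). In the highly connected pieces we force many edges at once, by switching along truncated alternating cycles and repairing the degrees with flows (Section 6). Sections 7 and 8 combine these tools.

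## 2. Preliminaries

Graphs are finite and loopless, and may have parallel edges. Fix $r\ge 3$. *Bounded* means bounded in terms of $r$, unless other parameters are named.

For $X\subseteq V$, let $E(X)$ be the set of edges *inside* $X$, that is, with both ends in $X$. Let $\delta(X)$ be the set of edges with exactly one end in $X$, and put $d(X)=|\delta(X)|$. We call $X$ *connected* if $G[X]$ is. The cut $\delta(X)$ is *odd* if $|X|$ is odd, *nontrivial* if both sides have more than one vertex, and a *bond* if both sides are connected.

We identify sets with their indicator vectors and write $z(F)=\sum_{e\in F}z(e)$. The *boundary* of $z\in\mathbb R^E$ is the vector $\partial z$ given by $\partial z(v)=z(\delta(v))$. Let $P(G)$ be the convex hull of the perfect matchings. Each point of $P(G)$ is the mean of a random perfect matching.

We use Menger's theorem, the fact that a real circulation can be rounded up or down on each edge to an integer circulation, and the following three results.

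**(F1)** (Edmonds [4].) A vector $y$ lies in $P(G)$ if and only if $y\ge0$, $\partial y=\mathbf 1$, and $y(C)\ge1$ for every odd cut $C$. In a connected graph of even order every odd cut contains an odd bond, so there it suffices to check nontrivial odd bonds.

**(F2)** (Lau [11].) There is an absolute positive integer $c_0$ with the following property. Let $T_1,T_2,\dots$ be disjoint vertex sets of a graph, such that any two vertices in the same $T_i$ are joined by $c_0k$ edge-disjoint paths. Then there are $k$ edge-disjoint forests, in each of which every $T_i$ lies in one component.

**(F3)** (Important cuts; see [2, Chapter 8].) Let $a$ be a vertex and $Z$ a vertex set not containing $a$. Among the connected sets $X\ni a$ with $X\cap Z=\emptyset$ and $d(X)\le k$, at most $4^k$ are maximal under inclusion. (The cuts of these maximal sets are important $(a,Z)$-cuts.)

In an $r$-graph the constant vector $x=\frac1r\mathbf 1$ lies in $P(G)$, so every edge lies in a perfect matching. Odd cuts have size congruent to $r$ modulo $2$. Call an $r$-graph *reduced* if it is connected and every nontrivial odd cut has at least $r+2$ edges.

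We fix the constants
$$\beta=r(r+2),\qquad \gamma=\frac1{(r+1)(r+2)},\qquad \eta=\frac{\gamma}{100},\qquad n=\frac{100}{\eta\gamma},$$
$$b=\frac{4n}{\eta}\bigl(1+(r+1)4^{r+1}\bigr),\qquad \nu=100b,\qquad \kappa=c_0\nu,\qquad q=\kappa(\kappa+1).$$

**Signed walks.** The *double cover* $\widetilde H$ of a graph $H$ has vertices $(v,\pm)$. Each edge $e=uv$ lifts to the two edges $(u,\sigma)(v,-\sigma)$. A flow in $\widetilde H$ *projects* to a vector on $E(H)$: sending $t$ units from $(u,\sigma)$ along a lift of $e$ adds $\sigma t$ to coordinate $e$. A unit flow from $(u,\sigma)$ to $(v,\tau)$ then projects to a vector with boundary $\sigma\mathbf 1_u-\tau\mathbf 1_v$.

A *signed walk* is the projection of a walk in $\widetilde H$. Thus it is a walk in $H$ whose edges are counted with alternating signs. Shortening the lifted walk to a path preserves the boundary and makes every entry at most $2$ in absolute value.

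**Lemma 3.** Let $G$ be reduced and $0<\varepsilon\le1/\beta$. Let $w$ be a random integer vector with $\partial w=\mathbf 1$, whose negative part $w^-$ satisfies $\mathbb E\,w^-(e)\le\varepsilon$ for every edge $e$. Then
$$y=(1-\beta\varepsilon)\,\mathbb Ew+\beta\varepsilon x\in P(G).$$

*Proof.* Clearly $y\ge0$ and $\partial y=\mathbf 1$. Let $C$ be a nontrivial odd cut, of size $c\ge r+2$. The integer $w(C)$ is odd and at least $-w^-(C)$, so $w(C)\ge1-2w^-(C)$. Hence $y(C)\ge1-2\varepsilon c+\beta\varepsilon(c-r)/r\ge1$. ∎

## 3. A covering lemma for trees

Let $\mathcal S$ be a laminar family of vertex sets with a largest member, viewed as a rooted tree. The *state* of a perfect matching $M$ at a node $U$ is $M\cap\delta(U)$. Its *filling* at $U$ is $M\cap E(U)$.

Let $\mathcal M$ be a set of perfect matchings that is *closed under exchange*: if two members have the same state at a node, then giving the first the filling of the second produces a member. Let $\mathcal M(U,M)$ consist of the members that agree with $M$ outside $E(U)$.

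A *request* is a pair consisting of a node and a state. A matching *meets* the request if it has that state at that node. The request is *feasible for $(U,M)$* if some member of $\mathcal M(U,M)$ meets it.

**Lemma 4.** Suppose that at most $s$ states occur at each node, and that the following hold.

**(a)** For each node $U$ and each $M\in\mathcal M$, some $c$ members of $\mathcal M(U,M)$ meet all requests at children of $U$ that are feasible for $(U,M)$.

**(b)** There are numbers $\rho(U,W)\in\{0,\dots,h\}$, defined for nodes $W\subsetneq U$ and nondecreasing as $U$ grows, with the following property. Suppose that $R\supseteq U_0\supsetneq\dots\supsetneq U_N$ are nodes with $\rho(U_{j-1},U_j)=\rho(R,U_j)$ for $1\le j\le N$, and that $M,M'\in\mathcal M$ have the same state at $R$. Then some member of $\mathcal M$ has the state of $M$ at $U_0$ and the state of $M'$ at $U_N$.

Then, for the root $R$ and every $M\in\mathcal M$, some $k(s,c,h,N)$ members of $\mathcal M(R,M)$ meet all requests that are feasible for $(R,M)$.

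The argument is in the spirit of Colcombet's factorization theorem for trees [1].

*Proof.* Call a subtree $\mathcal A$ with top node $R$ *$k$-good* if, for every $M$, some $k$ members of $\mathcal M(R,M)$ meet all feasible requests at children of nodes of $\mathcal A$. Single nodes are $c$-good by (a).

There is a product rule. If $\mathcal A$ is $k$-good, and we attach $k'$-good subtrees at some children outside $\mathcal A$, then the union is $kk'$-good. Indeed, the $k$ matchings realize every feasible state at the top of each attached subtree. In each of these matchings, we change the fillings at all these disjoint tops simultaneously, in $k'$ ways.

Let $h(\mathcal A)$ be the maximum of $\rho(R,W)$ over $W\in\mathcal A\setminus\{R\}$, or $-1$ if $\mathcal A=\{R\}$. We show by induction on $i$ that every subtree with $h(\mathcal A)\le i$ is $k_i$-good, where $k_{-1}=c$.

Partition $\mathcal A$ into *tiles*, from the top down. The tile with top $U$ consists of $U$ and all its descendants $W\in\mathcal A$ such that
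$$\rho(U,X)<\rho(R,X)\quad\text{for all nodes $X$ with } W\subseteq X\subsetneq U.$$
Generation $0$ is the tile $\{R\}$. The children in $\mathcal A$ just outside a tile are the tops of tiles of the next generation. If $U\supsetneq W$ are tops in consecutive generations, then $\rho(U,W)=\rho(R,W)$.

Every tile is $k_{i-1}$-good by induction. So the union of the $N+1$ generations starting at any top $U$ is $k'$-good, where $k'=k_{i-1}^{N+1}$. Number the states at $U$ from $1$ to at most $s$. For each state, fix a list of $k'$ fillings witnessing this goodness.

For $a\in\{0,\dots,N\}$ and a map $I:\{1,\dots,s\}\to\{1,\dots,k'\}$, construct a matching as follows. Start with $M$ and process generations $a,\ a+N+1,\ a+2(N+1),\dots$ in order. At each top whose current state is $\sigma$, insert filling number $I(\sigma)$ from the list for $\sigma$.

Consider a request at a child of a node in a tile of generation $g\ge N$, met by some $M'\in\mathcal M(R,M)$. Let $U_0,\dots,U_N$ be the tops above it in generations $g-N,\dots,g$. Let $\sigma$ be any state at $U_0$ that occurs in $\mathcal M(R,M)$. By (b) and an exchange at $U_N$, some member with state $\sigma$ at $U_0$ meets the request. Hence so does some filling in the list for $\sigma$. Let $I(\sigma)$ be its number.

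The construction with this $I$ and with $a\equiv g-N \pmod{N+1}$ meets the request once $U_0$ is processed. Later steps do not change the state at the requested node. Requests with $g<N$ are met by taking $a=0$ and a suitable constant map $I$. Thus $k_i=(N+1)(k')^s$ works. ∎

## 4. The decomposition

In Sections 4–7, $G$ is a reduced $r$-graph and $\mathcal M$ is the set of all its perfect matchings. For $X\subseteq U$, let $d_U(X)$ be the number of edges between $X$ and $U\setminus X$. The *terminals* of $U$ are its vertices incident with $\delta(U)$.

The next lemma gives a simple edge version of an unbreakable decomposition (compare [3]).

**Lemma 5.** Let $U$ be connected, with $|U|\ge2$ and $d(U)\le2\kappa$. Then $U$ has a partition into at least two connected parts $g$, each with $d_U(g)\le\kappa$ and $d(g)\le2\kappa$, such that
$$\text{if } X\subseteq U \text{ and } d_U(X)\le\kappa,\text{ then } X \text{ or } U\setminus X \text{ meets at most } q \text{ parts.}\tag{1}$$

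*Proof.* Call $X\subsetneq U$ *small* if $d_U(X)\le\kappa$ and at most $\kappa$ edges of $\delta(U)$ have an end in $X$. Singletons are small. Take a partition of $U$ into as few connected small sets as possible. In (1), one of the two sides is small, so it suffices to show that a small set $X$ meets at most $q$ parts.

The set $X$ splits at most $\kappa$ parts. Treat each split part $Y$ in turn. Since
$$d_U(X\setminus Y)+d_U(Y\setminus X)\le d_U(X)+d_U(Y)\le2\kappa,$$
we may replace either $X$ by $X\setminus Y$, or $Y$ by $Y\setminus X$, keeping all sets small. In the end, the union of the parts met by the original $X$ is partitioned into at most $\kappa+1$ small sets. Each has at most $\kappa$ components, and these are small. By minimality, $X$ met at most $\kappa(\kappa+1)$ parts. ∎

Fix a vertex $v_0$. The set $V_0=V\setminus\{v_0\}$ is connected, since otherwise it would have an odd component with fewer than $r$ outgoing edges. Apply Lemma 5 recursively, starting from $V_0$. We obtain a rooted tree of connected sets, called *nodes*, whose leaves are the singletons.

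Distances between children of a node $U$ are measured in the graph obtained from $G[U]$ by contracting each child. This graph is connected and has maximum degree at most $\kappa$.

A child $g$ of $U$ is *bypassable* if it contains no terminal of $U$, and any two lifts of terminals of $U$ that are connected in the double cover of $G[U]$ are also connected in the double cover of $G[U\setminus g]$.

**Lemma 6.** Every node has at most $\Delta_0$ non-bypassable children, where $\Delta_0$ is bounded.

*Proof.* Only boundedly many children of $U$ are within distance $q$ of a child containing a terminal. Let $g$ be any other child.

Every component $X$ of $G[U\setminus g]$ has $d_U(X)\le\kappa$. If it contains a terminal, it meets more than $q$ children. By (1), all terminals lie in one component $C_g$. Moreover, the connected set $\hat g=U\setminus C_g$ meets at most $q$ children, and $d_U(\hat g)\le\kappa$. If $g$ is not bypassable, then $G[C_g]$ is bipartite and $G[U]$ is not.

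Suppose that two such non-bypassable children $g,h$ are at distance more than $3q$. Call a component of $G[U\setminus(\hat g\cup\hat h)]$ *linking* if it is adjacent to both $\hat g$ and $\hat h$. A linking component meets more than $q$ children. If there were two, one of them would have $d_U\le\kappa$, contradicting (1).

We can therefore choose proper $2$-colourings $\varphi$ of $G[C_g]$ and $\psi$ of $G[C_h]$ that agree on the only linking component. Use $\varphi$ on $\hat h$ and the components adjacent to it, and $\psi$ on $\hat g$ and the components adjacent to it. This properly $2$-colours $G[U]$, a contradiction. So all such children are within distance $3q$ of one another. ∎

The *level* of a node is the number of steps to a bypassable child on the path to it from the root. A *$j$-pole* is a maximal node of level $j$. Distinct $j$-poles are disjoint.

Call a bipartition of the double cover of $G[U]$ *anchored* if every component of the subgraph induced by either side contains a lift of a terminal of $U$.

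**Lemma 7.** Let $W\subseteq U$ be nodes whose levels differ by at least $t$. If the cut of an anchored bipartition for $U$ contains a lift of an edge of $E(W)$, then it contains lifts of at least $t$ distinct edges of $E(U)$.

*Proof.* The restriction of an anchored bipartition to a child $g$ is anchored. Indeed, a component of a restricted side is either an entire original component or has an edge leaving the lift of $g$.

Suppose that $g$ is bypassable and the cut has an edge over $E(g)$. The two ends of this edge are connected, within their own sides, to lifts of terminals. These two lifts are also connected over $U\setminus g$. Hence the cut has an edge over $E(U\setminus g)$.

Apply this at every step to a bypassable child between $U$ and $W$. The resulting edges lie over pairwise disjoint subsets of $E(U)$. ∎

Assign to each edge one of its ends other than $v_0$, called its *home*. The edge *belongs to* every node containing its home. Its *level* is the level of the leaf formed by its home. An edge set $B$ is *$\Delta$-thin in $U$* if every node contained in $U$ has at most $\Delta$ children to which edges of $B$ belong.

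**Lemma 8.** Let $B$ be a set of edges belonging to $U$ that is $\Delta$-thin in $U$. Then $B$ can be partitioned into at most $k(r,\Delta)$ classes $A$ with the following property: whenever a perfect matching $M$ contains an edge of $A$, some member of $\mathcal M(U,M)$ contains all of $A$.

*Proof.* Apply Lemma 4 to the tree of nodes contained in $U$ to which edges of $B$ belong. We may take $s=2^{2\kappa}$, and (a) holds with $c=\Delta s$.

For nodes $W\subsetneq R$, let $K(R,W)$ be the set of vectors in $\{0,\pm1\}^{\delta(W)}$ that are restrictions of integer vectors $z$ supported on $E(R)$ with $\partial z=0$. This set grows with $R$. Put $\rho(R,W)=|K(R,W)|\le3^{2\kappa}$ and $N=9\beta\kappa^2$.

To verify (b), take $R,U_0,\dots,U_N,M,M'$ as there. For $1\le j\le N$, the restriction of $M'-M$ to $\delta(U_j)$ lies in $K(R,U_j)=K(U_{j-1},U_j)$. Take a witness supported on $E(U_{j-1})$, and let $z_j$ be its restriction to $E(U_{j-1}\setminus U_j)$. Then $\|\partial z_j\|_1\le2\kappa$.

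Pairing positive with negative edge copies at each vertex decomposes $z_j$ into signed walks of boundary zero and at most $\kappa$ other signed walks. Discard the former and shorten the latter. We may thus assume $\|z_j\|_\infty\le2\kappa$, without changing $\partial z_j$.

Let $w_j$ equal $M'$ on edges with an end in $U_j$, and $M+z_j$ elsewhere. Then $\partial w_j=\mathbf 1$. Also $w_j$ agrees with $M$ on $\delta(U_0)$ and with $M'$ on $\delta(U_N)$. Its negative entries lie in $E(U_{j-1}\setminus U_j)$, and these $N$ sets are disjoint.

Apply Lemma 3 with $j$ uniformly random and $\varepsilon=2\kappa/N$. A random perfect matching with the resulting mean has both required states with probability at least $1-4\kappa\beta\varepsilon>0$. This proves (b).

For each state at $U$, Lemma 4 now gives a bounded list of fillings. Together with the state, these cover every edge of $B$ lying in a perfect matching with that state. For each $e\in B$ and each state, record the number of a filling that covers $e$ in this sense, or $0$ if there is none. Partition $B$ by these records. ∎

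## 5. Shielding

Given $y\in P(G)$, call an edge $f$ *rich* if $y(f)\ge\frac1{r+1}$. An edge set $\Omega$ is *safe for $y$* if all its edges are rich and every nontrivial odd bond meeting $\Omega$ has at least $r+2$ rich edges. Since $\frac1{r+1}=\frac1{r+2}+\gamma$, safety implies
$$y(C)\ge1+\gamma|C\cap\Omega|\quad\text{for every nontrivial odd bond }C.\tag{2}$$
Every edge set is safe for $x$.

**Lemma 9.** There is a bounded $L$ with the following property. For every $i$-pole $U$ and every perfect matching $M$, there is $y\in P(G)$, equal to $M$ outside $E(U)$, for which the set of edges inside the $(i+L)$-poles contained in $U$ is safe.

*Proof.* Choose a bounded integer $t$ so large that $\varepsilon=4\kappa/t$ satisfies $(1+2\kappa\beta)\varepsilon\le\frac1r-\frac1{r+1}$. Let $M'$ be a random perfect matching with mean $x$. Independently, choose $j$ uniformly from $\{i+1,\dots,i+t^2\}$.

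Consider a $j$-pole $W\subseteq U$. The restriction of $M-M'$ to $E(W)$ consists of alternating cycles and at most $\kappa$ alternating paths between terminals of $W$. Lift one such path to the double cover of $G[W]$, and let its ends be $a,a'$.

Call an edge *deep* if it is inside a node of level at least $j+t$. Every minimal $a$–$a'$ cut in this double cover is the cut of an anchored bipartition. By Lemma 7, such a cut has at least $t$ edges if it contains a lift of a deep edge. Apply Menger's theorem with unlimited capacity on the other edges. We obtain $t$ paths from $a$ to $a'$, no two of which share a lift of a deep edge. Choose one of them uniformly at random and project it.

Let $z$ be the sum of these projections, over all the alternating paths and all $j$-poles $W\subseteq U$. Let $w$ equal $M'+z$ inside these poles and $M$ elsewhere. Then $\partial w=\mathbf 1$.

We always have $|z(f)|\le2\kappa$. Given $j$, the mean of $|z(f)|$ is at most $2\kappa/t$ if $f$ is deep. For a fixed $f$, at most $t$ values of $j$ put $f$ inside a $j$-pole without making it deep. Hence $\mathbb E|z(f)|\le\varepsilon$ for all $f$.

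Lemma 3 now gives a random perfect matching with two properties. It has the state of $M$ at $U$ with probability at least $1-2\kappa\beta\varepsilon$. It contains each edge inside an $(i+t^2)$-pole in $U$ with probability at least $\frac1r-\varepsilon$. Condition on the former event, replace the matching by $M$ outside $E(U)$, and let $y$ be the mean. All edges inside the $(i+t^2)$-poles in $U$ are rich for $y$.

Put $L=t^2+r+2$. Let $C$ be a nontrivial odd bond with an edge inside an $(i+L)$-pole in $U$, and let $W$ be the $(i+t^2)$-pole containing that pole. If $C\subseteq E(W)$, then all edges of $C$ are rich, and there are at least $r+2$ of them.

Otherwise, intersect the two sides of $C$ with $W$. Each resulting component contains a terminal of $W$, because a component without one would be an entire side of $C$, giving $C\subseteq E(W)$. So this bipartition of $W$ lifts to an anchored one. By Lemma 7, $C$ has at least $r+2$ edges in $E(W)$, and these are rich. ∎

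## 6. Forcing many edges at once

We first show how to cancel the boundaries of many random vectors with small congestion. The basic step adapts Tutte's idea of lifting modular flows.

**Lemma 10.** Let $S$ be a subgraph of $G$, and let $p,\zeta\in(0,1]$. For each $e$ in a finite set $T$, let $u_e$ be a random vector with $\Pr(\partial u_e\ne0)\le p$. Suppose that $\partial u_e$ takes at most $D$ nonzero values, each the boundary of a signed walk in $S$.

Then $T$ can be partitioned into at most $k(D,\zeta)$ classes with the following property. For each class $A$ there are a vector $z$ supported on $S$ and real random variables $\theta_e=\theta_e(u_e)$, for $e\in T$, such that:

1. $\|z\|_\infty\le4p+\zeta$ and $\partial\bigl(z+\sum_{e\in T}\mathbb E\,\theta_eu_e\bigr)=0$;
2. $\theta_e=1$ for $e\in A$;
3. each $e\in T$ is either *regular*, meaning $0\le\theta_e\le1$, or else *negligible*, meaning $\mathbb E|\theta_e|\le\zeta$.

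*Proof. The basic step with parameter $m$.* Suppose that some indices $e$ are each given an amount $t_e\in[0,m]$ and the boundary $\pi_e$ of a signed walk in $S$. We produce two *outcomes*. Each consists of a vector $z$ on $S$ and numbers $t'_e\in\{t_e,\,t_e-2m\}$ with
$$\|z\|_\infty\le4m,\qquad \partial z=-\sum_e t'_e\pi_e.$$
Moreover, each $e$ *succeeds*, meaning $t'_e=t_e$, in at least one of the two outcomes.

For each $e$, add to $\widetilde S$ an arc from the start to the end of the lifted walk. There is a real circulation $\phi$ with value $t_e$ on the arc of $e$, for every $e$. Round $-\phi/m$ to an integer circulation $\chi$. Round $\chi/2$ to an integer circulation $\psi_1$, and put $\psi_2=\chi-\psi_1$. On each added arc, $\psi_1,\psi_2\in\{0,-1\}$, and at least one of them is $0$. The circulations $\phi+2m\psi_1$ and $\phi+2m\psi_2$ have all entries at most $2m$ in absolute value. Their restrictions to $\widetilde S$ project to the two required vectors.

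*Iteration.* Put $m=\zeta/(8D)$. Enumerate the nonzero values of $\partial u_e$ as $\pi_{e,\alpha}$, with probabilities $p_{e,\alpha}$, for $1\le\alpha\le D$. Unused indices have probability $0$. First partition $T$ according to the integers $n_\alpha=\lfloor p_{e,\alpha}/m\rfloor$. Fix one part and declare its members *active*. Start with $z=0$ and with totals $\lambda_{e,\alpha}=0$ for all $e\in T$.

Perform the following basic steps, each using the boundaries $\pi_{e,\alpha}$ for one value of $\alpha$. Only active indices with positive amounts take part.

- *Phase one.* For each $\alpha$, perform one step with parameter $2m$ and amounts $\min(p_{e,\alpha},2m)$.
- *Phase two.* For each $\alpha$, perform $n_\alpha$ steps with parameter $m$ and amounts $\min(p_{e,\alpha}-\lambda_{e,\alpha},m)$.

Each step branches into its two outcomes. In a branch, we add the outcome's vector to $z$ and its numbers $t'_e$ to the totals $\lambda_{e,\alpha}$. Each active index stays active in exactly one branch: one in which it succeeds, or the first if it did not take part.

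Since $m\sum_\alpha n_\alpha\le p$, there are at most $D+1/m$ steps along each branch. The final active sets, over all parts and branches, are the classes. At the end of a branch, $\|z\|_\infty\le8mD+4p$, and the totals are as follows.

- An index that is still active has $\lambda_{e,\alpha}=p_{e,\alpha}$ for all $\alpha$.
- An index dropped in phase one has $\sum_\alpha|\lambda_{e,\alpha}|\le4mD\le\zeta$.
- Every other index has $0\le\lambda_{e,\alpha}\le p_{e,\alpha}$. Indeed, a failure in phase two subtracts at most $2m$ from a total that is at least $2m$.

Put $\theta_e=\lambda_{e,\alpha}/p_{e,\alpha}$ on the event $\partial u_e=\pi_{e,\alpha}$. On the event $\partial u_e=0$, put $\theta_e=1$ if $e$ is still active, and $\theta_e=0$ otherwise. ∎

Call an edge set $A$ *$(y,\Omega)$-forceable* if some $y'\in P(G)$ equals $y$ outside $\Omega$ and equals $1$ on $A$.

**Proposition 11.** Let $j\ge1$, and let $\Omega$ be safe for $y\in P(G)$. Let $T$ be a set of edges $e$ belonging to distinct $j$-poles $g_e$, whose parents $U$ all satisfy $E(U)\subseteq\Omega$. After discarding a bounded number of edges for each parent, $T$ can be partitioned into a bounded number of $(y,\Omega)$-forceable sets.

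*Proof.* Several times we partition $T$ into boundedly many classes and continue with one class, still called $T$.

**Step 1: balls and hubs.** Let $\Lambda=\nu(q+1)+q$. Discard $e$ if $g_e$ is within distance $\Lambda+q+1$ of a non-bypassable child of its parent $U$. By Lemma 6, this discards boundedly many edges per parent.

For each remaining $e$, define the following unions of children of $U$ by their distance from $g_e$:

- the *ball* $B_e$, at distance at most $\Lambda$;
- the *inner zone*, at distance at most $q$;
- *annulus $i$*, for $1\le i\le\nu$, at distances from $i(q+1)$ to $i(q+1)+q$.

Each ball is a connected union of $j$-poles and contains no terminal of $U$. Thus every edge with an end in a ball lies in $\Omega$, and balls with different parents are disjoint. After a bounded partition of $T$, all balls are disjoint.

The set $U\setminus B_e$ meets more than $q$ children, namely some of those on a path from $g_e$ to a child containing a terminal. So (1) gives:
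$$\text{every } X\subseteq B_e \text{ with } d(X)\le\kappa \text{ meets at most } q \text{ children of } U.\tag{3}$$
In particular, if such an $X$ is connected and contains an end of $e$, then it lies in the inner zone.

An *$i$-hub* of $B_e$ is a component of the subgraph induced by annulus $i$ that meets both extreme distance layers of that annulus. Each hub meets more than $q$ children. Each hub contains an edge joining two children, so a ball has boundedly many hubs. A path from the inner zone to the outside of $B_e$ meets an $i$-hub in at least two vertices before leaving the ball, for every $i$. Fix a *base vertex* in each hub.

**Step 2: networks.** Fix $i$, and contract all $i$-hubs of all balls in the graph $(V,\Omega)$. By (1), two hubs with the same parent cannot be separated by at most $\kappa$ edges. So (F2) gives $\nu$ edge-disjoint forests, each of which connects the $i$-hubs of each parent.

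Take one of these forests together with the subgraphs induced by the $i$-hubs. For each parent $U$ that has a ball, let $S^U$ be the component containing the $i$-hubs of $U$. Call $S=\bigcup_U S^U$ a *network of index $i$*. Altogether there are $\nu^2$ networks, and each edge lies in at most $2\nu$ of them.

Next consider each pair $(S,U)$ in turn. If some remaining $e$ with parent $U$ makes $S^U\cup G[B_e]$ non-bipartite, choose one such $e$, add $G[B_e]$ to $S^U$, and discard $e$. This discards at most $\nu^2$ edges per parent. Afterwards:

**(N1)** Each edge lies in at most a fraction $3/\nu$ of the networks.

**(N2)** For each remaining $e$ with parent $U$, every signed walk in $G[B_e]$ with both ends in $S^U$ has the same boundary as some signed walk in $S^U$.

Property (N2) holds because $S^U$ is connected, and either $S^U$ is non-bipartite or $S^U\cup G[B_e]$ is bipartite.

**Step 3: truncated switches.** Let $M$ be a random perfect matching with mean $y$. For each $e=uv\in T$ we define a random subgraph $Q_e$. For $Z\subseteq V$, put
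$$\lambda(Z)=\min\{d(X):Z\subseteq X\subseteq B_e\},$$
with value $\infty$ if $Z\not\subseteq B_e$. This function is monotone and subadditive.

If $e\in M$, let $Q_e$ be empty. Otherwise choose an $M$-alternating cycle $O$ through $e$. One exists because $e$ lies in a perfect matching. If $\lambda(V(O))\le4n$, let $Q_e=O$.

In the remaining case, take the shortest initial segment of the path $O-e$, starting at $u$, whose vertex set has $\lambda\ge n$. Without its last vertex, this segment lies in the inner zone by (3). So the segment lies in the ball and has $\lambda\le n+r\le2n$. Do the same starting at $v$. The two segments are disjoint, since otherwise $\lambda(V(O))\le4n$.

By Menger's theorem, each segment is joined to $V\setminus B_e$ by $n$ edge-disjoint paths. For each segment choose one of these paths uniformly at random, and call it a *connector*. Let $Q_e$ be the subpath of $O$ through $e$ between the first vertices of the two connectors.

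Let $s_e$ be $+1$ on $E(Q_e)\setminus M$, $-1$ on $E(Q_e)\cap M$, and $0$ elsewhere. In all cases $M+s_e$ is a $0/1$ vector with value $1$ on $e$.

In all cases there is also a connected set $X_e$ in the inner zone that contains $u$, $v$ and $V(Q_e)$, and has $d(X_e)\le4n$. Put $\varphi(a)=\Pr(a\in X_e)$. Then
$$\int_0^1 d(\{\varphi\ge\tau\})\,d\tau=\sum_{aa'\in E}|\varphi(a)-\varphi(a')|\le4n.$$
Choose $\tau\in(0,\eta]$ such that the deterministic set $W_e=\{\varphi\ge\tau\}$ has $d(W_e)\le4n/\eta$. This set lies in the inner zone and contains $u$ and $v$. An edge outside $E(W_e)$ lies in $Q_e$ with probability less than $\eta$.

We enlarge $W_e$. For each neighbour $a\notin W_e$ of $W_e$, add all maximal connected sets $Y$ with $a\in Y\subseteq B_e\setminus W_e$ that have at most $r+1$ outgoing edges in $G-W_e$. Call the result $W'_e$. By (F3), $d(W'_e)\le b$. The construction gives the following property.

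**(W)** If $X\subseteq B_e$ is connected, meets $W_e$, and satisfies $|\delta(X)\setminus E(W_e)|\le r+1$, then $X\subseteq W'_e$.

Indeed, every component of $G[X\setminus W_e]$ is contained in one of the added sets.

By (3), $W'_e$ does not contain an entire hub. Each $S^U$ is connected and contains a hub, so a network meeting $W'_e$ uses an edge of $\delta(W'_e)$. By (N1), at most a fraction $3b/\nu=3/100$ of the networks meet $W'_e$.

Partition $T$ according to the set of networks that are vertex-disjoint from $W'_e$. Continue with one class, and call these networks *clear*. Call the edges of $\bigcup_{e\in T}E(W_e)$ *hot*.

**Step 4: approximate forcing.** Fix any network $S$, of index $i$. If $Q_e$ is a path, extend it at each end along the connector until the first vertex in an $i$-hub, and then along a path inside that hub to its base vertex. Extend the signs of $s_e$ alternately along this walk, obtaining a signed walk $u_e$. If $Q_e$ is empty or a cycle, put $u_e=s_e$. Then $u_e$ is supported on $E(B_e)$, and $\|u_e\|_\infty\le5$.

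By (N2), Lemma 10 applies with bounded $D$, with $p=1$ and with $\zeta=1/n$. Apply it for every network $S$, and let $A_1$ be a class of the common refinement of the resulting partitions. For each $S$ we obtain a vector
$$y^S=y+z+\sum_{e\in T}\mathbb E\,\theta_eu_e,\qquad \partial y^S=\mathbf 1,$$
in which $\theta_e=1$ for all $e\in A_1$.

Form a random vector $M^S$ from $M$ by adding $s_e$, with conditional probability $\theta_e$, for each regular $e$. Since the balls are disjoint, $M^S$ is a $0/1$ vector. It equals $1$ on $A_1$. If $f$ is not hot, then $\mathbb EM^S(f)\ge y(f)-\eta$.

The difference $y^S-\mathbb EM^S$ vanishes outside $\Omega$. At an edge $f\in\Omega$, connectors contribute at most $2/n$ to its absolute value, and a negligible index contributes at most $5/n$. Paths in hubs and the vector $z$ contribute at most $7$, and only if $f\in S$. Averaging over $S$ and using (N1), we get
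$$\operatorname{avg}_S\bigl|y^S(f)-\mathbb EM^S(f)\bigr|\le 7/n+21/\nu\le8/n.\tag{4}$$

Let $C$ be an odd cut. Suppose that $C$ avoids $S$ and the used parts of all connectors. Then the two ends of each path $Q_e$ lie on the same side of $C$. So every $s_e(C)$ is even, and $M^S(C)$ is odd and hence at least $1$. By the union bound,
$$\operatorname{avg}_S\mathbb EM^S(C)\ge1-(2/n+3/\nu)|C\cap\Omega|\ge 1-3|C\cap\Omega|/n.\tag{5}$$

Put $y_1=(1-\eta)\operatorname{avg}_Sy^S+\eta y$. Then $y_1=y$ outside $\Omega$. From (2), (4), (5) and $\eta\gamma=100/n$ we obtain
$$y_1(f)\ge3/n\quad(f\in\Omega),\qquad y_1(C)\ge1+3|C\cap\Omega|/n\tag{6}$$
for every nontrivial odd bond $C$. Thus $y_1\in P(G)$. Furthermore,
$$y_1(e)\ge1-2\eta\quad(e\in A_1),\qquad y_1(f)\ge y(f)-2\eta\quad(f\text{ not hot}).\tag{7}$$

**Step 5: exact forcing.** Fix a clear network $S$, of index $i$. Now let $M$ be a random perfect matching with mean $y_1$. We define new $Q_e$, $s_e$ and $u_e$ for $e\in A_1$.

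If $e\in M$, let $Q_e$ be empty. Otherwise choose an $M$-alternating cycle through $e$. If this cycle has at most one vertex in the $i$-hubs of $B_e$, then it lies in $B_e$, and we take it as $Q_e$. If not, follow it from $e$ in both directions until it first reaches an $i$-hub, and take the resulting path as $Q_e$. Define $s_e$ as before. When $Q_e$ is a path, obtain $u_e$ by extending $s_e$ inside the hubs to their base vertices. Otherwise put $u_e=s_e$.

We have $\|u_e\|_\infty\le3$, and $\Pr(u_e\ne0)\le2\eta$ by (7). Apply Lemma 10 to $A_1$ with $p=2\eta$ and $\zeta=1/n$. For each resulting class $A$ we obtain
$$y_2=y_1+z+\sum_{e\in A_1}\mathbb E\,\theta_eu_e .$$
Regard each $e\in T\setminus A_1$ as regular, with $\theta_e=0$ and $s_e=u_e=0$.

We have $\partial y_2=\mathbf 1$, and $y_2=y$ outside $\Omega$. Since $S$ contains no hot edge, $y_2=1$ on $A$. It remains to show that $y_2\in P(G)$. Below, "rich" refers to $y$.

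Every entry of $y_2-y_1$ has absolute value at most $6\eta+8\eta+1/n\le15\eta$. By (7), and since $17\eta<\gamma$,
$$y_2(f)\ge\tfrac1{r+2}\quad\text{for every rich edge $f$ that is not hot.}\tag{8}$$
A hot edge $f\in E(W_e)$ has $y_2(f)=\mathbb E(M+\theta_es_e)(f)$. This is nonnegative if $e$ is regular. It is nonnegative by (6) if $e$ is negligible. Hence $y_2\ge0$.

Let $C$ be a nontrivial odd bond. If $C$ avoids $\Omega$, then $y_2(C)=y(C)\ge1$. If $C$ has $r+2$ rich edges that are not hot, then $y_2(C)\ge1$ by (8). By safety, in the remaining case $C$ contains a hot edge, say in $E(W_e)$, and at most $r+1$ edges of $C\cap\Omega$ are not hot.

Clear networks contain no hot edges. By (N1), at most a fraction $3(r+1)/\nu\le3/100$ of the networks contain a non-hot edge of $C$. So some clear network $S'$ avoids $C$.

The hubs of $B_e$ with the index of $S'$ are connected to one another in $S'$, so they all lie on one side of $C$. The other side $X$ is connected, meets $W_e$, and avoids these hubs. Therefore $X\subseteq B_e$. It follows that $C\subseteq\Omega$ and that all hot edges of $C$ lie in $E(W_e)$. By (W), $X\subseteq W'_e$.

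Since $S$ is clear, it is vertex-disjoint from $X$. Consequently
$$y_2(C)=\mathbb E(M+\theta_es_e)(C).$$
If $e$ is negligible, this is at least $1$ by (6). Suppose that $e$ is regular. When $Q_e$ is a path, its ends lie in $S$ and hence outside $X$. So $s_e(C)$ is always even. Both $M(C)$ and $(M+s_e)(C)$ are therefore odd and nonnegative, and every convex combination of them is at least $1$.

Thus $y_2\in P(G)$, and $A$ is $(y,\Omega)$-forceable. ∎

## 7. Reduced graphs

**Lemma 12.** Let $0\le\ell-i\le2L$. Let $\mathcal U$ be a set of $i$-poles such that $\Omega=\bigcup_{U\in\mathcal U}E(U)$ is safe for $y$. Then the edges of level $\ell$ belonging to these poles can be partitioned into boundedly many $(y,\Omega)$-forceable sets and one set that is $\Delta$-thin in every $U\in\mathcal U$, where $\Delta$ is bounded.

*Proof.* For $j=\ell,\ell-1,\dots,i$, we maintain a set of remaining edges that is $\Delta$-thin in every $j$-pole, for a bounded $\Delta$. For $j=\ell$, all the given edges may remain, by Lemma 6.

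Suppose that $j>i$. In every $j$-pole, partition the remaining edges as in Lemma 8. Number the classes, and choose a representative edge from each. For each class number, apply Proposition 11 to the representatives with that number.

Consider a resulting forceable set of representatives. Write a point witnessing this as a convex combination of perfect matchings. By Lemma 8, each of these matchings can be changed inside the disjoint $j$-poles so that it contains all the represented classes. These changes lie in $\Omega$. Hence the union of these classes is $(y,\Omega)$-forceable, and we remove it.

Only classes with discarded representatives remain. Each node of level $j-1$ has boundedly many bypassable children to which such classes belong, and at most $\Delta_0$ non-bypassable children. So the remainder is $\Delta'$-thin in every $(j-1)$-pole, for a bounded $\Delta'$. There are at most $2L$ rounds. ∎

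**Proposition 13.** Let $f$ be an edge of a reduced $r$-graph $G$. Then boundedly many perfect matchings containing $f$ cover all edges that lie in a perfect matching with $f$.

*Proof.* Build the decomposition with $v_0$ an end of $f$.

*Levels at most $2L$.* For each $\ell\le2L$, apply Lemma 12 with $i=0$, $y=x$ and $\Omega=E(V_0)$. A point witnessing that a set is forceable has value $1/r>0$ on $f$. So that set lies in a perfect matching containing $f$.

Partition the thin remainder by Lemma 8, with $U=V_0$. If some edge of a class lies in a perfect matching with $f$, then so does the whole class.

*A local claim for higher levels.* Let $U$ be an $i$-pole and $M$ a perfect matching. We claim that boundedly many members of $\mathcal M(U,M)$ cover all edges of level $\ell=i+2L+1$ belonging to $U$.

Take $y$ from Lemma 9, and apply Lemma 12 to the $(i+L)$-poles contained in $U$. Each forceable set lies in a member of $\mathcal M(U,M)$, because $y=M$ outside $E(U)$. In each $(i+L)$-pole $W\subseteq U$, partition the thin remainder by Lemma 8.

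The home of a remaining edge $e$ lies in an $\ell$-pole, which contains no terminal of its parent. So $e$ is inside an $(i+2L)$-pole. Lemma 9, applied to $W$ and $M$, shows that $e$ lies in a member of $\mathcal M(W,M)$. Hence so does its whole class. We can change the fillings of all the disjoint poles $W$ simultaneously, covering one class in each at a time. This proves the claim.

*Combining the levels.* For every $i\ge0$ and every $i$-pole $U$, number the at most $2^{2\kappa}$ states that occur at $U$. For each state, fix a list of $k'$ fillings given by the claim, where $k'$ is bounded. The *type* of an edge of level $i+2L+1$ belonging to $U$ is a map
$$I:\{1,\dots,2^{2\kappa}\}\to\{1,\dots,k'\}$$
that selects, for each state at $U$, a filling containing that edge.

For each $a\in\{0,\dots,2L+1\}$ and each map $I$, start with a perfect matching containing $f$. For $i=a,\ a+(2L+2),\ a+2(2L+2),\dots$ in turn, insert in every $i$-pole the filling that $I$ selects for its current state. The edge $f$ is never changed.

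After step $i$, the matching contains all edges of level $i+2L+1$ and type $I$. Later steps do not change these edges, because their homes lie in no pole of higher level. So these boundedly many matchings cover all edges of level greater than $2L$. ∎

## 8. Proof of Theorem 1

The components of an $r$-graph are $r$-graphs, so we may assume that $G$ is connected. Fix a vertex $v_0$. Let $\mathcal S$ be a maximal laminar family of odd sets $U\subseteq V\setminus\{v_0\}$ with $d(U)=r$. It contains $V\setminus\{v_0\}$ and all its singleton subsets.

For a non-singleton $U\in\mathcal S$, obtain $G_U$ by shrinking $V\setminus U$ and each child of $U$ to single vertices. This is an $r$-graph, and it is reduced by the maximality of $\mathcal S$.

Let $\mathcal M$ be the set of perfect matchings of $G$ with exactly one edge in $\delta(U)$ for every $U\in\mathcal S$. It is closed under exchange, and the states at $U$ are the $r$ edges of $\delta(U)$. Members of $\mathcal M$ correspond to choices of a perfect matching in every $G_U$, such that each parent and child agree on their common cut. Since every edge of an $r$-graph lies in a perfect matching, any perfect matching of any $G_U$ extends to a member of $\mathcal M$.

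We check the hypotheses of Lemma 4. Condition (a) is Proposition 13 applied to $G_U$.

For nodes $W\subsetneq U$, let $\Gamma(U,W)$ be the bipartite graph that joins a state at $U$ to a state at $W$ when some member of $\mathcal M$ has both. By exchange, these relations compose along chains.

Each $\Gamma(U,W)$ is the support of a doubly stochastic matrix. It suffices to show this when $W$ is a child of $U$. The vector $x$ is positive and satisfies all nontrivial odd-cut inequalities of $G_U$ strictly, so it lies in the relative interior of $P(G_U)$. It is therefore the mean of a distribution giving positive probability to every perfect matching of $G_U$. The joint distribution of the two states, multiplied by $r$, is the required matrix.

Let $\rho(U,W)$ be $r$ minus the number of components of $\Gamma(U,W)$. These components partition the states at $W$, and the partition can only become coarser as $U$ grows. So $\rho$ is nondecreasing in $U$.

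To verify (b), put $N=r$ and take $R,U_0,\dots,U_r,M,M'$ as there. For $j\ge1$, the states of $M$ and $M'$ at $U_j$ have a common neighbour in $\Gamma(R,U_j)$. Since $\rho(U_{j-1},U_j)=\rho(R,U_j)$, they lie in the same component of $\Gamma(U_{j-1},U_j)$.

Let $Z_j$ be the set of states at $U_j$ compatible with the state of $M$ at $U_0$. Then $|Z_0|=1$, and $Z_j$ is the neighbourhood of $Z_{j-1}$ in $\Gamma(U_{j-1},U_j)$. Double stochasticity gives $|Z_j|\ge|Z_{j-1}|$, with equality only if $Z_{j-1}$ and $Z_j$ together form a union of components.

Equality holds for some $j\le r$. This $Z_j$ contains the state of $M$ at $U_j$, and hence also that of $M'$. It follows that $Z_r$ contains the state of $M'$ at $U_r$. This proves (b).

Now apply Lemma 4 once for each of the $r$ states at the root. Every edge of $G$ occurs as a state at a leaf in some member of $\mathcal M$. So the resulting bounded family of perfect matchings covers $G$. ∎
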